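\documentclass[12pt]{amsart}
\usepackage[textwidth=430pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\G{\mathbb G}
\renewcommand\O{\mathcal O}
\renewcommand\k{\mathsf k}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cY{\mathcal Y}
\newcommand\sA{\mathsf A}
\newcommand\sB{\mathsf B}
\newcommand\sC{\mathsf C}
\newcommand\sD{\mathsf D}
\newcommand\sR{\mathsf R}
\newcommand\sS{\mathsf S}
\newcommand\sW{\mathsf W}
\newcommand\sZ{\mathsf Z}
\newcommand\eps{\epsilon}
\DeclareMathOperator\vir{vir}
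\DeclareMathOperator\pt{pt}
\DeclareMathOperator\vd{vd}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\td{td}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\Res{Res}

\begin{document}
\title[Stable pairs and Schottky curves]{Stable pair invariants of local surfaces, Seiberg-Witten invariants, and Schottky curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kool expressed one contribution to the stable pair theory of a local surface $X=K_S$ in terms of Seiberg-Witten invariants: that of pairs lying in the zero section, with the maximal number of point insertions. We remove both restrictions. For every smooth projective surface, every curve class and any number of points, we compute the contribution of every $\C^*$-fixed component. The formula involves only the Seiberg-Witten invariants of $S$ and explicit series attached to a family of Schottky curves which does not depend on $S$.

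There are two applications. (1) The contribution of each splitting of the curve class is a rational function of $q$, invariant under $q\leftrightarrow q^{-1}$. (2) For nef and big classes, Kool's formula holds for the full theory of $X$.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a smooth connected complex projective surface, $\k:=c_1(K_S)$, and $X$ the total space of $K_S$. The torus $\C^*$ scales the fibres of $X$, with equivariant parameter $t$. For $\beta\in H^2(S,\Z)$, the stable pair invariants of $X$ with $m$ point insertions form the series
\[
\sZ^P_\beta(X,\tau_0(\pt)^m):=\sum_\chi q^\chi\int_{[P_\chi(X,\beta)^{\C^*}]^{\vir}}\frac{\tau_0(\pt)^m}{e(N^{\vir})}.
\]
The Hilbert scheme $H_\beta$ of divisors in class $\beta$ has a virtual cycle of dimension $\vd(\beta):=\beta(\beta-\k)/2$. Its tautological integrals are the Poincar\'e invariants, which equal the Seiberg-Witten invariants \cite{DKO,CK}. Kool \cite[Thm.~1.1, Cor.~1.2]{K} proved that, \emph{for $m=\vd(\beta)$}, the pairs \emph{scheme theoretically supported on $S$} contribute
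\begin{equation}\label{kool}
t^m\,SW(\beta)\,(q^{1/2}+q^{-1/2})^{\beta(\beta+\k)}.
\end{equation}

For smaller $m$ this contribution is governed by universal series \cite{KT1}, which G\"ottsche-Shende \cite{GS} evaluated when $\k$ is numerically trivial. Kool-Thomas \cite{KT2} computed one further component, the vertical one, when $S$ has a smooth connected canonical divisor. Gholampour-Thomas \cite{GT} gave formulae which reduce all components to integrals over products of Hilbert schemes. Other methods apply to special geometries, such as toric surfaces \cite{AKMV}, local curves \cite{Sch}, and the reduced theories of K3 and abelian surfaces \cite{OP}. We evaluate the integrals of \cite{GT} for all components and all $S$. This includes $p_g(S)=0$, where the virtual cycles of $H_\beta$ can be non-zero in arbitrarily large dimension.

The answer is expressed through a Schottky curve of genus $r$. Put
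\[
Q:=-q,\qquad \mathsf s_j:=2-Q^j-Q^{-j},\qquad x_j:=\frac{jt\,Q^j}{1-Q^j}.
\]
Let $p_1,\dots,p_r$ be formal variables. Let $\gamma_j$ be the M\"obius transformation multiplying $\zeta_j(w):=(w-w_j^-)/(w-w_j^+)$ by $p_j$. Write $\Gamma$ for the free group on the $\gamma_j$ and $\Gamma_j:=\langle\gamma_j\rangle$. The fixed points $w_j^\pm\in\Q(q,t)[[p]]$ are determined, order by order, by
\begin{equation}\label{constraints}
\sum_{\gamma\in\Gamma/\Gamma_j}(\gamma w_j^+-\gamma w_j^-)=jt,\qquad
\prod_{\gamma\in\Gamma/\Gamma_j}\frac{\gamma w_j^-}{\gamma w_j^+}=Q^j .
\end{equation}
At $p=0$ they are $w_j^-=x_j$ and $w_j^+=x_j+jt$. Define
\begin{gather*}
x:=\sum_{\gamma\in\Gamma}(\gamma w-\gamma 0),\qquad
y:=w\prod_{\gamma\neq1}\frac{\gamma w}{\gamma\infty},\qquad
\omega_j:=\sum_{\gamma\in\Gamma_j\backslash\Gamma}d\log\zeta_j(\gamma w),\\
p_{ij}:=\exp\int_w^{\gamma_jw}\omega_i=\prod_{\gamma\in\Gamma_i\backslash\Gamma/\Gamma_j}\frac{\zeta_i(\gamma w_j^-)}{\zeta_i(\gamma w_j^+)},\qquad
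h_j:=\Res_{w_j^-}x\,d\log y .
\end{gather*}
Here $(p_{ij})$ is the multiplicative period matrix \cite{MD}. For $i=j$ the factor $\gamma=1$ is to be read as $p_j$. Everything is expanded in $p$, and residues are taken coefficientwise. Since $x=w+O(p)$, we can use $x$ as coordinate. We will see that $h_j=jt\,\mathsf s_j\,p_j(1+O(p))$, so series in $p$ are also series in $h$.

Set $\Lambda_n(x):=Q^ny(x+nt)$. We need four kinds of series. The first two are
\begin{gather}
\sA_{ij}:=1/p_{ij}\quad(i\neq j),\qquad \sA_{jj}:=h_j/p_{jj},\label{A}\\
\sB_j^2:=\frac{p_j}{p_{jj}}\exp\sum_{i=1}^r\ \sum_{\substack{0\le n,l\le i\\ n\ne l}}\sgn(l-n)\Res_{x=x_i}\omega_j(x+nt)\log\frac{1-\Lambda_l/\Lambda_n}{\zeta^i_{nl}},\label{B}
\end{gather}
where $\zeta^i_{0i}:=\zeta_i(w(x))$, $\zeta^i_{i0}:=1/\zeta_i(w(x+it))$, and $\zeta^i_{nl}:=1$ otherwise. The square root is fixed by
\begin{equation}\label{B0}
\sB_j|_{p=0}=\mathsf s_j\prod_{0<n<j}\Big(1-Q^n\,\frac{x_j+nt}{x_j}\Big).
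\end{equation}
Next let $\mathcal Z:=\prod_{\{\gamma\}}\prod_{n\geq1}(1-p_\gamma^n)$. Here $\{\gamma\}$ runs over the primitive conjugacy classes of $\Gamma$, with $\gamma$ and $\gamma^{-1}$ counted separately, and $p_\gamma$ is the multiplier. Put $\Delta_j:=w_j^--w_j^+$ and
\[
I_j:=(\Res_{w_j^-}+\Res_{w_j^+})\log\frac{dw}{dx}\;d\log\big((w-w_j^-)(w-w_j^+)\big).
\]
On the $j$th handle $dx$ has two zeros $b$, at $\zeta_j=\pm\sqrt{-p_j}+\cdots$. Define $\sD=1+O(p)$ by
\begin{equation}\label{D}
\sD^2:=\frac{dy}{dx}\Big|_{x=0}\ \mathcal Z^{-12}\prod_{j=1}^r\frac{h_j^2\,e^{I_j}}{p_j\,\Delta_j^2\,\prod_b\frac{d\log y}{d\log\zeta_j}(b)}.
\end{equation}
The proof will show that setting $p_r=0$ in these series gives those for $r-1$. So they make sense for all indices, with all but finitely many $p_j$ equal to zero. The last series comes from a theta function:
\begin{equation}\label{C}
\begin{split}
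\Theta(v)&:=\sum_{(n_j)\in\bigoplus_{j\geq1}\Z}\ \prod_j p_{jj}^{\binom{n_j}2}\big(v^j/\sB_j\big)^{n_j}\prod_{i<j}p_{ij}^{n_in_j},\\
\sC&:=\mathrm{Coeff}_{v^0}\Big[\Theta(v)\exp\Big(-\sum_{j\geq1}\frac{v^j}{j\,\mathsf s_j}\Big)\Big].
\end{split}
\end{equation}
Each coefficient of $\sC$ in $p$ is a finite sum.

Given classes $\beta_1,\dots,\beta_r$, let $\mathcal D_j\subset S\times H_{\beta_j}$ be the universal divisors. Write the K\"unneth decomposition as $c_1(\O(\mathcal D_j))=\beta_j+\xi_j+h_j$, with $\xi_j\in H^1\otimes H^1$ and $h_j\in H^2(H_{\beta_j})$. We substitute these classes for the variables $h_j$. With $\partial_j:=\partial/\partial h_j$, set
\[
\Upsilon:=\frac12\sum_{i,j}\int_S\xi_i\xi_j\Big[\Big(\sum_l\beta_l\partial_l+\frac1{12}\big(\sum_l\xi_l\partial_l\big)^2\Big)\log\sA_{ij}+\k\,\partial_i\log\frac{\sB_j}{\sA_{jj}^{1/2}}\Big].
\]
This class vanishes when $b_1(S)=0$. Our main theorem is:

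\begin{theorem}\label{main}
For any $S$, $\beta$ and $m\geq0$, the series $\sZ^P_\beta(X,\tau_0(\pt)^m)$ equals
\[
\sum_{\beta=\sum j\beta_j}\int_{\prod_j[H_{\beta_j}]^{\vir}}\Big(\sum_j jh_j\Big)^m
\prod_{i<j}\sA_{ij}^{\beta_i\beta_j}\prod_j\sA_{jj}^{\vd(\beta_j)}\sB_j^{\beta_j\k}\cdot
\sC^{\k^2}\,\sD^{\chi(\O_S)}\,e^{\Upsilon}.
\]
The sum is finite, since each $\beta_j$ is effective or zero. The summand is the contribution of the fixed pairs which have thickness $j$ in the fibre direction along a divisor of class $\beta_j$.
\end{theorem}

The integrals in the theorem are linear combinations of products of Seiberg-Witten invariants of the $\beta_j$. The summand $\beta_1=\beta$ with $m=\vd(\beta)$ only sees $h=0$, and gives \eqref{kool}. For local $\PP^2$ in degree $d$ we obtain
\begin{equation}\label{P2}
\sum_{d=\sum jd_j}\mathrm{Coeff}_{h^0}\ \Big(\sum_j jh_j\Big)^m\prod_{i<j}p_{ij}^{-d_id_j}\prod_jp_{jj}^{-d_j(d_j+3)/2}\,\sB_j^{-3d_j}\cdot\sC^9\,\sD .
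\end{equation}

We give two applications. Rationality and symmetry of the \emph{total} series are part of the GW/PT correspondence (see \cite{Par}). They turn out to hold term by term.

\begin{corollary}\label{rational}
Each summand in Theorem \ref{main} is a rational function of $q$ and is invariant under $q\leftrightarrow q^{-1}$.
\end{corollary}

In \cite{K}, formula \eqref{kool} is transferred to $X$ for irreducible $\beta$, and conditionally for sufficiently ample $\beta$ when $-K_S$ is nef.

\begin{corollary}\label{nef}
Let $S$ be arbitrary, $\beta$ nef with $\beta^2>0$, and $m=\vd(\beta)\geq0$. Then $\sZ^P_\beta(X,\tau_0(\pt)^m)$ is given by \eqref{kool}.
\end{corollary}

The proof borrows several ideas. The equations of Section \ref{loopsec} are a version of Nekrasov's $qq$-character equations \cite{N}. Gluing translated cuts into a spectral curve goes back to Nekrasov-Okounkov \cite{NO}. The shape of $\sD$ is familiar from matrix models \cite{EKK}, and $\mathcal Z$ is Zograf's product \cite{MT}. Extracting a universal series from a blow-up is the method of Nakajima-Yoshioka \cite{NY}, and our flop argument is that of Li-Ruan and Hu-Li \cite{LR,HL}.

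\section{Reduction to universal series}

\subsection{Virtual cycle}
Let $N:=K_S\otimes\mathfrak t$, where $c_1(\mathfrak t)=t$. Pushing a $\C^*$-fixed stable pair down to $S$ gives $\bigoplus_{n=0}^{r-1}F_n\otimes N^{-n}$ for some $r$. Here $\O_S\to F_0\to F_1\to\cdots$ is a chain of stable pairs on $S$, and every such chain occurs. By \cite[App.~B]{PT}, dualizing identifies a family of stable pairs on $S$ with a family of inclusions $\O\subset I_Z(C)$. Duality is functorial. So the fixed scheme is the union of the nested Hilbert schemes of chains
\[
J_0\supset J_1\supset\cdots\supset J_r=\O,\qquad J_n=I_{Z_n}(D_{n+1}+\cdots+D_r),
\]
with $[D_j]=\beta_j$ and $\sum j\beta_j=\beta$. On these $\tau_0(\pt)=\sum jh_j$. Put $\G_n:=J_n-1$ and $\G:=\sum\G_nN^n$ in $K$-theory. The sheaf of the pair pushes down to $-\G^\vee$. Hence the virtual tangent bundle of $P_\chi(X,\beta)$ restricts to
\begin{equation}\label{T}
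T=R\Gamma\big(-\G^\vee+N\G-(1-N)\G\G^\vee\big).
\end{equation}
Its fixed part is $R\Gamma(\O)-\sum_{n=0}^rR\mathrm{Hom}(J_n,J_n)+\sum_{j=1}^rR\mathrm{Hom}(J_j,J_{j-1})$. This is the virtual tangent bundle used in \cite{GT}, so the two virtual cycles agree \cite[Thm.~4.6]{Sie}. Let $k_n$ be the length of $Z_n$. By \cite[Thm.~5 and its $\ell$-step version]{GT}, the cycle pushes forward to
\begin{equation}\label{GT}
\prod_{j=1}^rc_{k_{j-1}+k_j}\big(R\Gamma(\O(\mathcal D_j))-R\mathrm{Hom}(J_j,J_{j-1})\big)\cap\prod_n[S^{[k_n]}]\times\prod_j[H_{\beta_j}]^{\vir}.
\end{equation}
Multiply these Chern classes by $q^\chi/e(N^{\vir})$, integrate over $\prod S^{[k_n]}$, and sum over all $k_n$. This gives a class $\sW$ on $\prod H_{\beta_j}$, which we must compute.

\subsection{The local model}
Replace $S$ by $\C^2$ with tangent weights $\eps_1,\eps_2$, and $\O(D_j)$ by the trivial bundle of weight $h_j$. Write
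\[
\eps:=\eps_1+\eps_2,\quad \hbar:=\eps_1\eps_2,\quad \tau:=t-\eps,\quad P:=(1-e^{-\eps_1})(1-e^{-\eps_2}),\quad a_n:=\sum_{j>n}h_j.
\]
Then $N=e^\tau$, and $R\Gamma$ is division by $P$. Fixed points are tuples of partitions $\mu=(\mu^0,\dots,\mu^{r-1})$, with $J_n=e^{a_n}\big(1-P\sum_{(i,j)\in\mu^n}e^{-i\eps_1-j\eps_2}\big)$. The classes in \eqref{GT} become genuine representations \cite{CO}, so $\mu$ has localization weight $\mathsf w_\mu=q^{|\mu|}e(T_\varnothing-T_\mu)$. We write $\langle\,\cdot\,\rangle$ for the normalized average with these weights.

Logarithms of series are taken by factoring out the leading term. We treat $\log q$ and the logarithms of elements of $\Q(t)^*$ as additive formal symbols. In particular $\log(-1)=0$. The signs lost in this way are recovered from \eqref{leading} below.

For a character $V=\sum\pm e^a$, let $f[V]:=\sum\pm f(a)$. With $\td(\partial):=\prod_i\eps_i\partial/(1-e^{-\eps_i\partial})$ and $f:=\td(\partial_x)(\frac12x^2\log x-\frac34x^2)$, define
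\[
\cE:=-f[P\,T^{\mathrm{mov}}]-\tfrac12\log q\cdot(x^2-\eps x)[\G].
\]
Here ``mov'' refers to the weight of $\mathfrak t$, and $f$ is Taylor expanded at the non-zero multiples of $t$. So $\cE$ has degree two in the classes $\ch_a(\G_n)$. Up to a factor independent of $q$ and $t$, we have $\mathsf w_\mu=\exp((\cE_\mu-\cE_\varnothing)/\hbar)$. Put
\[
\cF:=\cE_\varnothing+\hbar\log\sum_\mu\mathsf w_\mu .
\]

\begin{proposition}\label{universal}
\textup{(i)} $\cF$ is a power series in $h,\eps,\hbar$. So is every $k$th cumulant of the $\ch_a(\G_n)$, and this cumulant is divisible by $\hbar^{k-1}$.

\textup{(ii)} $\log\sW=\int_S\cF$, where $h_j,\eps,\hbar$ are replaced by $c_1(\O(\mathcal D_j)),-\k,c_2(S)$.

\textup{(iii)} Inserting a polynomial in the $\ch_a(\G_n|_{\pt})$ multiplies $\sW$ by the same polynomial in the $\langle\ch_a(\G_n)\rangle|_{\eps=\hbar=0}$.
\end{proposition}

\begin{proof}
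Insert $\exp\sum\int_Ss_{n,a}\ch_a(\G_n)$, where the $s_{n,a}$ are even classes on $S$ with formal coefficients. Divide by the term in which all $k_n=0$. The recursion of \cite{EGL} applies to products of Hilbert schemes \cite[\S5]{GNY} and over a base \cite[\S4]{KT1}. It expresses each coefficient of the result as a universal polynomial in the $\int_SM$, where $M$ runs over monomials in $c_1(\O(\mathcal D_j))$, $c_i(S)$, $s_{n,a}$.

Before the final integration over a power of $S$, the recursion uses only proper push-forwards, and it is equivariant. So the same polynomials work for disjoint unions of copies of $\C^2$ with independent weights. There $\int M$ is a sum of values of $M/\hbar$, and the series is multiplicative by localization. The functions $M/\hbar$ are linearly independent, so for any finite set of monomials these sums are Zariski dense. Hence the logarithm of the universal series is linear in the $\int_SM$.

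One copy of $\C^2$ now gives (i). Grothendieck-Riemann-Roch accounts for $\cE_\varnothing$, which gives (ii). Taking the $s_{n,a}$ to be multiples of the point class gives (iii).
\end{proof}

Write $\cF=\cF_0+\eps\cF_1+\eps^2\cF_2+\hbar\cF_3+\cdots$. Taylor expansion in (ii) and Noether's formula give the formula of Theorem \ref{main}, with series satisfying
\begin{equation}\label{logs}
\begin{aligned}
\log\sA_{ij}&=\partial_i\partial_j\cF_0,&\qquad \log\sB_j&=\tfrac12\partial_j^2\cF_0-\partial_j\cF_1,\\
\log\sC&=\cF_2-\cF_3,& \log\sD&=12\,\cF_3 .
\end{aligned}
\end{equation}
\emph{From now on $\sA_{ij},\sB_j,\sC,\sD$ denote these series. We must prove \eqref{A}--\eqref{C} for them.}

Their leading terms come from $k_n=0$. At a point of $\prod H_{\beta_j}$, Riemann-Roch gives
\begin{align*}
T&=\sum_{i<j}\beta_i\beta_j\sum_{a=j-i}^{j-1}(\mathfrak t^{-a}-\mathfrak t^{a+1})+\sum_j\sum_{a=0}^{j-1}\big(\vd(\beta_j)-a\,\beta_j\k\big)(\mathfrak t^{-a}-\mathfrak t^{a+1}),\\
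\chi&=-\sum_{i<j}i\,\beta_i\beta_j-\sum_j\Big(j\vd(\beta_j)+\tbinom{j+1}2\beta_j\k\Big).
\end{align*}
So at $h=0$ the lowest order terms in $q$ are, for $i<j$,
\begin{equation}\label{leading}
\sA_{ij}\sim\tfrac j{j-i}Q^{-i},\quad \sA_{jj}\sim-jtQ^{-j},\quad \sB_j\sim(-1)^j\tfrac{j!}{j^j}Q^{-\binom{j+1}2},\quad\sC\sim1,\quad\sD\sim1 .
\end{equation}
The right hand sides of \eqref{A}--\eqref{D} have the corresponding leading terms. Moreover $\sA_{jj}$ is homogeneous of degree one in $(h,t)$, and the other series have degree zero. The same is true of the right hand sides. Hence:

\medskip
\noindent$(*)$ \emph{To prove \eqref{A}--\eqref{D}, it suffices to compare logarithmic derivatives for $\delta=\partial_q$ and $\delta=\partial_t$, taken at fixed $h$.}
\medskip

Finally, if $h_r=0$ then the last factor of \eqref{GT} has a zero weight unless $\mu^{r-1}=\varnothing$. So the series are compatible as $r$ varies, and at $h=0$ only $\mu=\varnothing$ contributes.

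\section{The spectral curve}

\subsection{Loop equations}\label{loopsec}
Let $\mathbb A:=1+(1-N)\G$, $Y_n(x):=e(e^xJ_n^\vee)$, $Y_{-1}:=1$, and
\[
\cY(x):=e(e^x\mathbb A^\vee)=\prod_{n=0}^r\frac{Y_n(x-n\tau)}{Y_{n-1}(x-n\tau)}.
\]
Give the box $(i,j)$ of $\mu^n$ the position $x_\square:=n\tau+a_n-i\eps_1-j\eps_2$. Then $Y_n(x-n\tau)$ has a simple zero at $x_\square$ for each addable box, and a simple pole at $x_\square-\eps$ for each removable box. Put $\sS(x):=1+\hbar/(x(x+\eps))$. For $I=\{n_1>\dots>n_k\}\subset\{0,\dots,r\}$ define
\[
M_I(x):=\prod_{s<s'}C_{s'-s}(n_s-n_{s'})\prod_sQ^{n_s}\,\cY\big(x+n_st+(s-1)\eps\big),
\]
where $C_e(1):=1/\sS(t)$ and $C_e(d+1)/C_e(d):=\sS(dt-e\eps)/\sS(dt-e\eps+\tau)$. We expand in $q,h,\eps_i$, and then in Laurent series at $x=0$. We write $\equiv$ for equality modulo series without negative powers of $x$.

\begin{proposition}\label{qq}
For each $k$ we have $\sum_{|I|=k}\langle M_I\rangle\equiv0$. At $\eps=0$ this remains true after multiplying $M_I$ by $\log\cY(x')-\sum_{n\in I}\log\sS(x'-x-nt)$, where $x'$ is an independent variable.
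\end{proposition}

\begin{proof}
Let $\mu'$ be obtained by adding a box to $\mu^n$. From \eqref{T},
\[
T_{\mu'}-T_\mu=e^{\eps-x_\square}\mathbb A_{\mu'}-e^{\tau+x_\square}\mathbb A_\mu^\vee .
\]
Replace $x_\square$ in the two exponents by a variable $u$. The Euler class becomes $-\cY_{\mu'}(u-\eps)/\cY_\mu(u+\tau)$, and the two weights which cancel at $u=x_\square$ contribute $-1$ to it. Therefore
\begin{equation}\label{box}
\mathsf w_{\mu'}\Res_{u=x_\square-\eps}\cY_{\mu'}(u)+Q\,\mathsf w_\mu\Res_{u=x_\square-\eps}\cY_\mu(u+t)=0 .
\end{equation}
We also have $\cY_{\mu'}(u)/\cY_\mu(u)=\sS(u-x_\square)/\sS(u-x_\square-\tau)$.

The poles of $M_I$ near $x=0$ lie in $a_n+\Z\eps_1+\Z\eps_2$ for some $n<r$. They come from the factors indexed by $n$ and $n+1$. If both indices lie in $I$, then $Y_n$ cancels. Otherwise pair the pole of $(I,\mu')$, where $n\in I$ and $n+1\notin I$, with the pole of $(I',\mu)$, where $I'$ has $n+1$ in place of $n$. Since $\sS(x)=\sS(-x-\eps)$, the change in the constants $C_e$ equals the change in the remaining factors $\cY$. So the residues cancel by \eqref{box}. At $\eps=0$ the extra factor takes the same value on both members of the pair.
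\end{proof}

Using Proposition \ref{universal}(i), write
\[
\langle\log\cY\rangle=\lambda+\eps\alpha+\hbar\rho+\cdots,\qquad
\mathrm{Cov}(\log\cY(x),\log\cY(x'))=\hbar\,\mathsf c(x,x')+\cdots .
\]
Put $B:=(x-x')^{-2}-\mathsf c$. A subscript $n$ means evaluation at $x+nt$, except that $\lambda_n:=\lambda(x+nt)+n\log Q$. Let $\Lambda_n:=Q^ne^{\lambda(x+nt)}$. This agrees with the notation of the introduction by Proposition \ref{curve} below. Set $f_n:=\Lambda_n/(\Lambda_n-z)$, expanded in $1/z$.

Multiply the $k$th equation of Proposition \ref{qq} by $(-z)^{-k}$, shift $x$ by $-(k-1)\eps/2$, and sum over $k$. The terms of order $1$, $\eps$ and $\hbar$ give
\begin{gather}
\prod_n(z-\Lambda_n)\equiv0,\qquad \sum_nf_nB(x+nt,x')\equiv0,\label{L0}\\
\sum_nf_n\alpha_n+\frac12\sum_{n,l}\sgn(l-n)f_nf_l\lambda_n'\equiv0,\label{L1}\\
\sum_nf_n\big(\rho_n+\tfrac12\mathsf c_{nn}\big)-\sum_{n<l}f_nf_lB_{nl}\equiv0 .\label{L2}
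\end{gather}

Let $\phi$ be one of $\lambda-\log x$, $\mathsf c(\cdot,x')$, $\alpha$, $\rho$. Each coefficient of $\phi$ in $q,h$ is a rational function of $x$ which vanishes at $\infty$ and has poles only at $0,t,\dots,rt$. So $\phi$ is determined by the polar parts $\phi_n^-$. Two facts follow directly from the product formula for $\cY$:
\begin{equation}\label{side}
\Res_{x=nt}\log(\cY/x)=h_n\quad(n\geq1),\qquad \sum_n(\log(\cY/x))_n^-(x-n\eps)=0 .
\end{equation}

\begin{lemma}\label{recursion}
Equations \eqref{L0}--\eqref{side} determine each $\phi$ recursively in $h$. Suppose the other terms of its equation have $h$-coefficients which are rational in $x,q$, with poles near $0$ only at the $x_j$. Then the $h$-coefficients of $\phi$ are rational, with poles only at the points $x_j+nt$.
\end{lemma}

\begin{proof}
At $h=0$ we have $\Lambda_n=\Lambda_n^0:=Q^n(x+nt)$. Clear the denominators $z-\Lambda_n$. The polar parts $v_n$ of the next unknown coefficient then satisfy
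\[
\sum_nv_n\Lambda_n^0\prod_{l\neq n}(z-\Lambda_l^0)\equiv\text{known terms}.
\]
Set $z=\Lambda_n^0$ with $n\geq1$. In $\Q(t)[[x,q]][q^{-1}]$, the coefficient of $v_n$ is $x-x_n$ times a unit. So $(x-x_n)v_n$ is the sum of $\Res v_n$ and a known polar part. By \eqref{side} this determines $v_1,\dots,v_r$, and then $v_0$. Partial fractions give the second claim.
\end{proof}

\subsection{Solution by the Schottky curve}
For a reduced word $\gamma$, the difference $\gamma a-\gamma a'$ is divisible by the product of the multipliers of its letters. This holds provided $a,a'$ differ modulo $p$ from the repelling fixed point of the last letter. So the series of the introduction converge $p$-adically. Their coefficients have poles only at $x_j$ and $x_j+jt$. Telescoping over the cosets of $\Gamma_j$ turns \eqref{constraints} into
\begin{equation}\label{auto}
x(\gamma_jw)=x(w)-jt,\qquad y(\gamma_jw)=Q^jy(w).
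\end{equation}

Fix $j$ and put $\zeta:=\zeta_j$, $\zeta':=p_j/\zeta$. The functions on the $j$th handle form the ring $\cA_j:=\Q(q,t)[[\zeta,\zeta',(p_i)_{i\neq j}]]$. We have
\[
w=w_j^-+\Delta_j\frac\zeta{1-\zeta},\qquad \gamma_j^{-1}w=w_j^+-\Delta_j\frac{\zeta'}{1-\zeta'}.
\]
So every $\gamma w$ lies in $\cA_j$. Hence $x,y\in\cA_j$ and $\omega_i\in\cA_j\,d\zeta/\zeta$. Modulo $(\zeta,\zeta')^2$ and the other $p_i$,
\[
x=x_j+\Delta_j(\zeta-\zeta'),\qquad \log y=\log x_j+\Delta_j\big(\zeta/w_j^--\zeta'/w_j^+\big).
\]
This gives $h_j=jt\,\mathsf s_j\,p_j(1+O(p))$. It also shows that $\cA_j$ is a double cover of $\O_j:=\Q(q,t)[[x-x_j,p]]$, generated by $y$, with different $dx/d\log\zeta$. The covering involution $\sigma$ exchanges $\zeta$ and $\zeta'$ up to units. By \eqref{auto}, $w(x+jt)=\sigma(\gamma_j^{-1}w)$. Thus
\begin{equation}\label{glue}
Q^jy(x+jt)=\sigma y(x),\qquad \omega_i(x+jt)=\sigma\omega_i(x).
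\end{equation}

Call a tuple $(\phi_0,\dots,\phi_r)$ of Laurent expansions at $x_j$ \emph{holomorphic} if
\[
\phi_0\,dx\in\cA_j\,d\zeta/\zeta,\qquad\phi_j=\sigma\phi_0,\qquad\phi_n\in\O_j\ \text{ for }n\neq0,j .
\]
These tuples form the trace dual of the algebra $\cA_j\times\O_j^{r-1}$. Write $\Res_j$ for the residue at $x_j$. We will repeatedly use that $\Res_j(\vartheta+\sigma\vartheta)=0$ for $\vartheta\in\cA_j\,d\zeta/\zeta$.

\begin{proposition}\label{curve}
We have
\[
\lambda=\log y,\qquad\partial_i\lambda\,dx=-\omega_i,\qquad B\,dx\,dx'=\sum_{\gamma\in\Gamma}\frac{d(\gamma w)\,dw'}{(\gamma w-w')^2}.
\]
The $h$-coefficients of $\alpha$ and $\rho$ are rational. At each $x_j$, a tuple $\phi$ is holomorphic if and only if $\sum f_n\phi_n$ is regular.
\end{proposition}

\begin{proof}
The series $\log(y/x)$ vanishes at $\infty$ and at $p=0$. By \eqref{glue} it satisfies the first equation of \eqref{L0}, and \eqref{side} at $\eps=0$. So it equals $\lambda-\log x$ by Lemma \ref{recursion}.

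The values $\Lambda_n^0(x_j)$ are non-zero, and they are distinct apart from $\Lambda_0^0=\Lambda_j^0$. So $(\Lambda_n)$ is a unit which generates $\cA_j\times\O_j^{r-1}$. Regularity of $\sum f_n\phi_n$ means regularity of all $\sum\Lambda_n^k\phi_n$ with $k\geq1$. This proves the last claim.

It follows that the stated expressions for $B$ and $\partial_i\lambda$ solve, respectively, the second equation of \eqref{L0} and the derivative of the first. They also have the right residues. The recursion of Lemma \ref{recursion} gives the remaining claims.
\end{proof}

For rational expressions, the residue at $x=0$ of the $q$-expansion equals $\sum_j\Res_j$. We denote both by $\Res$. Put $\sR:=-6\,\mathsf c(x,x)$, which is the Bergman projective connection in the coordinate $x$. Also put
\[
\Phi_n:=\frac12\sum_{l\neq n}\sgn(l-n)\log(1-\Lambda_l/\Lambda_n).
\]

\begin{lemma}\label{corrections}
At $x_j$, let $\mathsf y:=\frac12(\lambda_0-\lambda_j)$. The tuple $(\alpha_n-\Phi_n')$ is holomorphic. The tuple $(\rho_n)$ becomes holomorphic after adding $\frac12\coth(\mathsf y)B_{0j}$ to $\rho_0$ and subtracting it from $\rho_j$. All $\Res_j\alpha_n$ and $\Res_j\rho_n$ vanish.
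\end{lemma}

\begin{proof}
We use the identity $f_nf_l=(\Lambda_lf_n-\Lambda_nf_l)/(\Lambda_l-\Lambda_n)$. It turns \eqref{L1} into $\sum f_n(\alpha_n-\Phi_n')\equiv0$.

Next consider $\sum_{n,l}f_nB(x+nt,x'+lt)-\sum_nf_n/(x-x')^2$. It has no pole along $x=x_j$ by \eqref{L0}, none along $x'=x_j$ by \eqref{side}, and none along $x=x'$. Setting $x'=x$ gives $\sum_nf_n(\sum_{l\neq n}B_{nl}-\mathsf c_{nn})\equiv0$. Adding half of this to \eqref{L2} gives
\[
\sum_nf_n\Big(\rho_n+\frac12\sum_{l\neq n}\frac{\Lambda_n+\Lambda_l}{\Lambda_n-\Lambda_l}B_{nl}\Big)\equiv0 .
\]
The terms of the inner sum with $\{n,l\}\neq\{0,j\}$ form a holomorphic tuple, which proves the claim about $\rho$.

For $\phi=\alpha,\rho$ we deduce $\Res_j\phi_n=0$ for $n\neq0,j$, and $\Res_j(\phi_0+\phi_j)=0$. By \eqref{side}, $\sum_i\Res_i\phi_j=0$. So $\Res_j\phi_j=0$ as well.
\end{proof}

\section{Calculation of the universal series}

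\subsection{Variation of the free energy}
Let $\delta=\partial_q$ or $\partial_t$, and let $\partial:=h_i\partial_i$. Both act at fixed $x$. Let $\Pi(x)=x\log x-x+O(1/x)$ be the primitive of $\log\cY$, and set
\[
\Pi_n(x):=\Pi(x+nt)+\big(nx+\tbinom n2t\big)\log Q,\qquad L_n:=\Pi_n'.
\]
Write $\langle\Pi_n\rangle=\pi_n+\eps g_n+\cdots$ and $\eta_n:=\delta\pi_n$. By Lemma \ref{corrections}, $g=\int\alpha$ has rational $h$-coefficients.

\begin{lemma}\label{variation}
We have
\begin{align}
\delta\partial\cF_0&=-\sum_n\Res\,\partial\lambda_n\,\eta_n,\label{V0}\\
\delta\partial\cF_1&=\sum_n\Res(\partial g_n\,\delta\lambda_n-\partial\lambda_n\,\delta g_n)+\frac12\sum_{n,l}\sgn(l-n)\Res\,\partial\lambda_n\,\delta\lambda_l,\label{V1}\\
\delta\cF_3&=-\sum_n\Res\,\rho_n\eta_n+\frac{\delta t}{24}\sum_nn\Res\big(2\sR_n+\lambda_n'^{\,2}\big).\label{V3}
\end{align}
\end{lemma}

\begin{proof}
By construction $\delta\cF=\langle\delta\cE\rangle$, where $\delta\cE$ is taken at fixed $\G_n$. Under a variation $\dot\G$, the class $PT$ changes by $N\mathbb A^\vee\dot\G-\mathbb A\dot\G^\vee$. With $\ell_n:=\log(Y_n/x)$ we have $\phi[\G_n]=-\Res\phi'\ell_n$ for regular $\phi$. Hence
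\[
d\cE(\dot\G)=\sum_n\Res\,\dot\ell_n\,\big[\td(\partial_x)\Pi_{n+1}(x-(n+1)\eps)-\td(-\partial_x)\Pi_n(x-n\eps)\big]^+ .
\]
Here $+$ denotes the regular part: the polar and $\log x$ terms come from the weight zero part of $T$, and are omitted. Now use $\dot\ell_n-\dot\ell_{n-1}=\dot L_n^-(x-n\eps)$ and sum by parts. Modulo $(\eps,\hbar)^2$ we get $d\cE(\dot\G)=\Omega(\dot L^-,\Pi^+)$, where
\[
\Omega(\phi,\Psi):=-\sum_n\Res\,\phi_n\big(\Psi_n+\tfrac\hbar{12}\Psi_n''\big)+\frac\eps2\sum_{n,l}\sgn(l-n)\Res\,\phi_n\Psi_l' .
\]

Modulo $\hbar$ averages factorize, so we may replace $\G$ by its mean. The symmetry of $d^2\cE$ and an integration by parts then give
\[
\delta\partial\cF=\Omega(\partial L^-,\delta\Pi^+)-\Omega(\delta L^-,\partial\Pi^+)=\Omega(\partial L,\delta\Pi).
\]
The terms of order $1$ and $\eps$ are \eqref{V0} and \eqref{V1}.

Now let $\eps=0$. We have
\begin{equation}\label{dPi}
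\delta\Pi_n=(\delta\Pi)(x+nt)+n\,\delta t\,L_n+nx\,\delta\log Q+\text{const}.
\end{equation}
The coefficients of $\delta\Pi$ are rational and vanish at $\infty$. So the first term drops out of $d(\delta\cE)$ by the residue theorem. Modulo $\hbar^2$, and up to a linear function of $h$ independent of $\hbar$, this leaves
\[
\delta\cE=-\sum_nn\Res\Big(\tfrac12\delta t\big(L_n^2-\tfrac\hbar{12}L_n'^{\,2}\big)+xL_n\,\delta\log Q\Big).
\]
Take the coefficient of $\hbar$ in the average. By \eqref{dPi} for $\eta_n$ and the residue theorem again, the terms containing $\rho$ sum to $-\sum\Res\rho_n\eta_n$. This gives \eqref{V3}.
\end{proof}

\subsection{The series $\sA_{ij}$ and $\sB_j$}

\begin{proposition}\label{AB}
Formulae \eqref{A} and \eqref{B} hold.
\end{proposition}

\begin{proof}
At $x_j$ we have $\lambda_j=\sigma\lambda_0$, so $k_j:=\pi_j-\sigma\pi_0$ is independent of $x$. The tuple $(\delta\lambda_n)$ is holomorphic by \eqref{L0}, and it has no residues. So $\eta_0\in\cA_j$, $\eta_j=\sigma\eta_0+\delta k_j$, and the other $\eta_n$ are regular. Since $\Res_j\lambda_j=h_j$, formula \eqref{V0} becomes $\delta\partial_j\cF_0=-\delta k_j$. Moreover
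\[
\partial_ik_j=-\int_w^{\gamma_j^{-1}w}\omega_i=\log p_{ij}.
\]
This proves \eqref{A}, by $(*)$.

At $x_j$ write $g_n=\Phi_n+\psi_n$. Put $u_{nl}:=\Lambda_l/(\Lambda_n-\Lambda_l)$. Then
\[
\delta\Phi_n=\tfrac12\sum_{l\ne n}\sgn(l-n)u_{nl}(\delta\lambda_n-\delta\lambda_l),
\]
and likewise for $\partial$. Since $u_{nl}+u_{ln}=-1$, the contribution of $\Phi$ to the first sum in \eqref{V1} cancels the second sum.

By Lemma \ref{corrections}, $(\psi_n')$ is holomorphic and $\Res_j\psi_0'=-\frac12$. So $\psi_0+\frac12\log\zeta$ lies in $\cA_j$ up to a constant, and $\kappa_j:=\psi_j-\sigma\psi_0$ is independent of $x$. Lift $\partial$ and $\delta$ to derivations of $\cA_j$ which kill $\zeta$. The differential $(\partial\psi_0\,\delta\lambda_0-\partial\lambda_0\,\delta\psi_0)\,dx$ is $d\zeta/\zeta$ times the Jacobian of $(\psi_0,\lambda_0,x)$ with respect to these two lifts and $\zeta\partial_\zeta$. So it lies in $\cA_j\,d\zeta/\zeta$, and its trace has no residue. Only the constants $\kappa_j$ survive in \eqref{V1}, and we obtain $\delta\partial_j\cF_1=-\delta\kappa_j$.

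It remains to find $\kappa_j$. At $x_i$, define $\Phi_n^\circ$ like $\Phi_n$, with the arguments of the logarithms divided by $\zeta^i_{nl}$. Put $\psi_n^\circ:=g_n-\Phi_n^\circ$. Then $\psi_0^\circ\in\cA_i$ up to a constant, and $\psi_i^\circ=\sigma\psi_0^\circ+\kappa_i-\frac12\log p_i$. The residue theorem for $g\,\omega_j$ gives
\[
\kappa_j=\tfrac12\log p_j+\sum_{i,n}\Res_i\Phi_n^\circ\,\omega_j(x+nt).
\]
At $x_i$, the terms with $\max(n,l)>i$ are regular or combine into traces of regular differentials. So they can be dropped. Now \eqref{logs} and $(*)$ give \eqref{B}.
\end{proof}

\subsection{The series $\sD$}

\begin{proposition}\label{propD}
Formula \eqref{D} holds.
\end{proposition}

\begin{proof}
By Lemma \ref{corrections},
\[
-\sum_n\Res_j\rho_n\eta_n=\tfrac12\Res_j(\eta_0-\sigma\eta_0)\coth(\mathsf y)B_{0j}.
\]
The right hand side involves only Poincar\'e series. These converge for generic complex $q,t$ and small $p$, so we may argue on an actual Riemann surface. The $j$th handle is an annulus, which doubly covers a disc around $x_j$ with two branch points $x_b$. At a ramification point $b$ let $\nu:=\sqrt{x-x_b}$ and $e_b:=d\lambda/d\nu$. Let $\sR_b$ be the value at $b$ of the Bergman projective connection in the coordinate $\nu$. Then
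\begin{gather*}
B_{0j}=-\frac1{16\nu^4}-\frac{\sR_b}{24\nu^2}+O(1),\qquad \mathsf y\coth\mathsf y=1+\tfrac13e_b^2\nu^2+O(\nu^4),\\
\frac{\eta_0-\sigma\eta_0}{2\mathsf y}=-\delta x_b+\tfrac23\nu^2\,\delta\log e_b+O(\nu^4).
\end{gather*}
The last expansion follows by integrating $\delta\mathsf y$. So the residue at $x_b$ is
\[
\tfrac1{24}\big(\sR_b\,\delta x_b-\delta\log e_b+\tfrac12e_b^2\,\delta x_b\big).
\]

Next compute $\sum_n\Res\lambda_n'\,\delta\lambda_n$ in two ways. At the branch points it is $-\frac12\sum_be_b^2\,\delta x_b$. By the residue theorem on the $x$-line it is
\[
-\delta\log\frac{dy}{dx}(0)+\delta t\sum_nn\Res\lambda_n'^{\,2},
\]
because $\lambda'$ has a simple pole at $x=0$. Substituting into \eqref{V3} gives
\[
24\,\delta\cF_3=\delta\log\frac{dy}{dx}(0)-\sum_b\delta\log e_b+\sum_b\sR_b\,\delta x_b+2\,\delta t\sum_jj\Res_j\sR(x+jt).
\]
The last two sums are evaluated in Lemma \ref{tau} of the appendix. The result is $\delta\log$ of \eqref{D}, and we conclude by $(*)$.
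\end{proof}

\section{Blow-up and applications}

\subsection{The series $\sC$}
Let $\widehat S$ be the bl\hspace{0pt}ow-up of $S=\PP^2$ in a point $o$, with exceptional curve $E$. Let $H$ be the class of a line. Fix an insertion $\mathsf i$ which is a polynomial in the $\ch_a(\G|_{\pt})$, for a point $\pt\neq o$. It is built from the restriction of the universal sheaf to the fibre over $\pt$. The stable pair series of the resolved conifold is
\[
\mathsf M(v)=\prod_{n\geq1}(1-Q^nv)^n=\exp\sum_{j\geq1}\frac{v^j}{j\,\mathsf s_j}.
\]

\begin{lemma}\label{flop}
$\ \sZ^P_{dH}(K_S,\mathsf i)=\mathrm{Coeff}_{v^0}\big[\mathsf M(v)^{-1}\sum_sv^s\,\sZ^P_{dH+sE}(K_{\widehat S},\mathsf i)\big]$.
\end{lemma}

\begin{proof}
The curve $E\subset K_{\widehat S}$ has normal bundle $\O(-1)^{\oplus2}$. Its flop is a toric 3-fold $X'$ containing $K_S$ as an open subset. The flopped curve $E'$ is the closure of the fibre over $o$. Let $\widetilde X$ be the common blow-up, with exceptional divisor $D=\PP^1\times\PP^1$.

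Deformation to the normal cone degenerates both $K_{\widehat S}$ and $X'$ to $\widetilde X\cup_DV$, where $V=\PP(\O(-1)^{\oplus2}\oplus\O)$. Everything is $\C^*$-equivariant with compact fixed loci, and $\mathsf i$ stays on $\widetilde X$. The degeneration formula \cite{LW} writes the invariants as pairings, on the Hilbert schemes $D^{[k]}$, of the push-forwards of the two relative virtual cycles.

Since $-K_V=3D$, a class on $V$ meeting $D$ in $k$ points has virtual dimension $3k$. The 3-fold $V$ is projective and $\dim D^{[k]}=2k$. So for $k>0$ the push-forward has negative cohomological degree, and it vanishes equivariantly. For $k=0$ the pairs on $V$ lie in $V\setminus D$ and contribute $\mathsf M$.

Hence the series of $K_{\widehat S}$ and $X'$ agree after division by the conifold series of $E$ and $E'$ respectively. Effective classes on $X'$ have the form $dH+sE'$ with $s\geq0$, and the fixed pairs with $s=0$ lie in $K_S$. Taking the coefficient of $dH$ proves the lemma.
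\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{AB} and \ref{propD}, only \eqref{C} remains. Let $U$ be its right hand side divided by $\sC$. We show that $U=1$.

For $d_j\geq0$, the virtual cycle of $H_{d_jH+n_jE}$ is the class of a linear subspace of dimension $\vd(d_jH)-\binom{n_j}2$. For $d_j<0$ this Hilbert scheme is empty. Passing from $d_jH$ on $S$ to $d_jH+n_jE$ on $\widehat S$ lowers $\beta_i\beta_j$, $\beta_j\k$, $\k^2$ by $n_in_j$, $n_j$, $1$ respectively. So summing over the $n_j$ multiplies the integrand on $S$ by $\Theta(v)/\sC$. Lemma \ref{flop} and Proposition \ref{universal}(iii) now give
\begin{equation}\label{vanish}
\sum_{d=\sum jd_j}\int_{\prod_j|d_jH|}\phi\cdot\sW\cdot(U-1)=0
\end{equation}
for every polynomial $\phi$ in the coefficients of $\log(y/x)$ at $x=\infty$. By the recursion of Lemma \ref{recursion},
\[
\log(y/x)=\sum_jh_j\Big(\frac1{x-x_j-jt}-\frac1{x-x_j}\Big)+O(h^2).
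\]
The functions in brackets are linearly independent. So \eqref{vanish} holds for every polynomial $\phi$ in the $h_j$.

Suppose $U\neq1$, and let $\prod h_j^{k_j}$ be a monomial of least degree occurring in $U-1$. Take $d=\sum jk_j$ and $\phi=\prod h_j^{\vd(k_jH)-k_j}$. A term of \eqref{vanish} vanishes unless $\vd(d_jH)\geq\vd(k_jH)-k_j$ for all $j$. This forces $d_j\geq k_j$, and hence $d_j=k_j$, for all $j$. The remaining term is $\sW|_{h=0}\neq0$ times the coefficient of our monomial. This is a contradiction.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{rational}]
All our series lie in $\Q(q,t)[[p]]=\Q(q,t)[[h]]$, and the classes $h_j,\xi_j$ are nilpotent. This gives rationality.

By \eqref{constraints}, replacing $Q$ by $Q^{-1}$ at fixed $p$ replaces $w_j^\pm$ by $-w_j^\mp$. So $\Gamma$ is conjugated by $w\mapsto-w$, with the generators inverted. Under this map $x$, $y$, $\omega_j$ change sign and $\zeta_j$ is inverted. Hence $h_j$, $p_{ij}$ and $\sD$ are unchanged. So is $\sB_j$, by the substitution $(x,n,l)\mapsto(-x-it,i-n,i-l)$ in \eqref{B} and $n\mapsto j-n$ in \eqref{B0}. By \eqref{C}, so is $\sC$.
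\end{proof}

\begin{proof}[Proof of Corollary \ref{nef}]
A non-zero summand has all $\vd(\beta_j)\geq0$ and $\sum\vd(\beta_j)\geq\vd(\beta)$. On the other hand
\[
\vd(\beta)-\sum_j\vd(\beta_j)=\sum_j(j-1)\vd(\beta_j)+\frac12\sum_jj\,\beta_j(\beta-\beta_j).
\]
Since $\beta$ is nef, $0\leq\beta_j\beta\leq\beta^2$. The Hodge index theorem gives $\beta_j^2\leq(\beta_j\beta)^2/\beta^2\leq\beta_j\beta$. Equality holds throughout only if $\beta_j$ is numerically equivalent to $0$ or to $\beta$. So only $\beta_1=\beta$ contributes. For this summand $\sA_{11}(0)=t\,\mathsf s_1$ and $\sB_1(0)=\mathsf s_1=(q^{1/2}+q^{-1/2})^2$, which gives \eqref{kool}.
\end{proof}

\begin{example}
We record two checks. First let $S$ have a smooth connected canonical divisor, and take $\beta_j=\k$ with all other classes zero. For $m=0$ the summand is $SW(\k)\,\sB_j(0)^{\k^2}$. By \eqref{B0}, this is the vertical contribution found in \cite[Thm.~1.4]{KT2}.

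Next take $r=1$ and write $p=p_1$, $\mathsf s=\mathsf s_1$. To first order,
\[
\sA_{11}=t\mathsf s(1+(6-\mathsf s)p),\quad\sB_1=\mathsf s(1+5p),\quad\sC=1-p,\quad\sD=1+(12-\mathsf s)p.
\]
For $d=m=1$, formula \eqref{P2} gives $-3t/\mathsf s=-3tq/(1+q)^2$. This agrees with $\int_{\PP^2}H\cdot e(\Omega_{\PP^2}\otimes\mathfrak t)=-3t$ on the space of lines. \hfill$\oslash$
\end{example}

\appendix
\section{The Bergman tau function}

We keep the notation of the proof of Proposition \ref{propD}, and write $\theta:=\log\zeta_j$ on the $j$th handle. The following lemma evaluates the Bergman tau function of $dx$ in Schottky coordinates. The variation of $\mathcal Z$ is known \cite{MT}, and we include the short argument.

\begin{lemma}\label{tau}
The expression $\sum_b\sR_b\,\delta x_b+2\,\delta t\sum_jj\Res_j\sR(x+jt)$ equals
\[
\delta\Big[-12\log\mathcal Z+\sum_j\big(I_j-\log(p_j\Delta_j^2)\big)+\sum_b\log\frac{d\theta}{d\nu}(b)\Big].
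\]
\end{lemma}

\begin{proof}
By Proposition \ref{curve}, the Bergman connection in a coordinate $u$ is
\[
s(w)\Big(\frac{dw}{du}\Big)^2+\{w,u\},\qquad s(w):=6\sum_{\gamma\neq1}\frac{\gamma'(w)}{(w-\gamma w)^2},
\]
where $\{w,u\}$ is the Schwarzian derivative. We treat the two summands separately. Near $x_j$ write $w=w(x)$ and $\bar w:=w(x+jt)$. Then
\begin{equation}\label{wbar}
\sigma w=\gamma_j\bar w,\qquad \delta\bar w=(\delta w)(x+jt)+j\,\delta t\,\bar w'.
\end{equation}
If a differential $\vartheta$ on the annulus has poles only at the points $b$, then $\Res_j(\vartheta+\sigma\vartheta)=\sum_b\Res_b\vartheta$.

\emph{First summand.} Apply the residue theorem on the $x$-line to $\vartheta=s(w)\,\delta w\,dw$. Its residue at $b$ is $-\frac12s(w)(dw/d\nu)^2\,\delta x_b$. With $\chi_j:=\delta\gamma_j\circ\gamma_j^{-1}$, equation \eqref{wbar} shows that the first summand contributes
\[
2\sum_j\Res_{w_j^-}\chi_j(w)\,s(w)\,dw .
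\]
As $\chi_j$ is a quadratic polynomial, the term of $\gamma$ in $s$ contributes only if exactly one fixed point of $\gamma$ is close to $w_j^-$. This means that $\gamma$ or $\gamma^{-1}$ is a cyclically reduced word beginning with $\gamma_j$. For such a word,
\[
\Res_{w_j^-}\frac{\chi_j(w)\,\gamma'(w)\,dw}{(w-\gamma w)^2}
\]
is the variation of $p_\gamma/(1-p_\gamma)$ when only the first letter is varied. This is seen by conjugating $\gamma$ to $w\mapsto p_\gamma w$. On the other hand,
\[
-\log\mathcal Z=\sum_\gamma\frac1{\mathrm{length}(\gamma)}\,\frac{p_\gamma}{1-p_\gamma},
\]
summed over all non-trivial cyclically reduced words. Using rotation and inversion of words, we get $\sum_j\Res_{w_j^-}\chi_js\,dw=-6\,\delta\log\mathcal Z$, as required.

\emph{Second summand.} For a function $u$ of $x$, put $\vartheta(u):=\delta\log u'\cdot d\log u'$. The residue theorem on the $x$-line and \eqref{wbar} give
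\begin{equation}\label{app1}
\sum_j\Res_j\big(\vartheta(w)+\vartheta(\bar w)\big)=-2\,\delta t\sum_jj\Res_j\{\bar w,x\}.
\end{equation}
Let $\varrho:=\log(dw/d\theta)=\log\big(\Delta_je^\theta/(1-e^\theta)^2\big)$. Then $d\varrho=d\log((w-w_j^-)(w-w_j^+))$, and
\[
\delta\log\theta'=\partial_\theta(\delta\theta),\qquad\delta\varrho=\delta\log\Delta_j+\varrho_\theta\,\delta\theta,\qquad\varrho_{\theta\theta}-\tfrac12\varrho_\theta^2=\{w,\theta\}=-\tfrac12 .
\]
Integration by parts therefore gives
\begin{align*}
\Res_j\big(\vartheta(w)-\vartheta(\theta)\big)+\delta\Res_j\log w'\,d\varrho
&=\Res_j(2\,\delta\log\theta'+\delta\varrho)\,d\varrho\\
&=\delta\log\Delta_j+\Res_j\delta\theta\,d\theta .
\end{align*}
The same holds for $\bar w$, with $\log p_j-\sigma\theta$ in place of $\theta$. Adding the two identities, the left hand side of \eqref{app1} becomes
\[
\sum_j\delta\big(\log(p_j\Delta_j^2)-I_j\big)+\sum_b\Res_b\big(\vartheta(\theta)+\delta\theta\,d\theta\big).
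\]
Finally expand $\theta$ in $\nu$ and use $\delta\nu=-\delta x_b/(2\nu)$. The residue at $b$ is
\[
\Big(\{\theta,\nu\}-\frac12\Big(\frac{d\theta}{d\nu}\Big)^2\Big)\delta x_b-\delta\log\frac{d\theta}{d\nu}(b)=\{w,\nu\}\,\delta x_b-\delta\log\frac{d\theta}{d\nu}(b).
\]
Substituting into \eqref{app1} completes the proof.
\end{proof}

\end{document}
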